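\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\Hd}{\mathcal H^{n-1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The Denjoy problem for $p$-harmonic functions]{The Denjoy problem for Lipschitz $p$-harmonic functions and nonlinear potentials on uniformly rectifiable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact countably $(n-1)$-rectifiable subset of $\R^n$ is removable for Lipschitz $p$-harmonic functions if and only if its $(n-1)$-dimensional Hausdorff measure vanishes. This holds for all $1<p<\infty$ and $n\ge2$, and also for the minimal surface equation.

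The main tool is a nonlinear version of the theorem that the Riesz transforms are bounded on uniformly rectifiable sets. For a class of strongly monotone fields $a$ that includes all scalar ones with Lipschitz dependence on the gradient, the solution of $-\di a(Du)=f\sigma$ has a nontangential maximal function of its gradient in $L^q(\sigma)$ whenever $f\in L^q(\sigma)$ and $q>2(n-1)/n$. Kernels, superposition and duality are unavailable here. We replace them by square function and nontangential estimates for the conormal gradient, and by a fixed point argument.
\end{abstract}

\maketitle

\section{Introduction}

The starting point of this paper is the classical link between removable singularities and singular integrals on Lipschitz graphs (see \cite{C}, \cite{MP}, \cite{NTV}). We look for the same link when the equation is nonlinear.

Let $n\ge2$, $N\ge1$ and $\M=\R^{N\times n}$. Given a field $a:\M\to\M$ and an $\R^N$-valued measure $\nu$, consider the system
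\begin{equation}\label{sys}
-\di a(Du)=\nu .
\end{equation}
We write $a\in\cA(\lambda,\Lambda)$ if, for all $z,\tilde z\in\M$,
\begin{equation}\label{mon}
(a(z)-a(\tilde z))\cdot(z-\tilde z)\ge\lambda|z-\tilde z|^2,\qquad |a(z)-a(\tilde z)|\le\Lambda|z-\tilde z|.
\end{equation}
In part of the paper we also assume the interior estimate
\begin{equation}\label{H}
\fint_{B(X,\theta r)}|Dv-(Dv)_{B(X,\theta r)}|^2\le C_a\theta^{2\alpha}\fint_{B(X,r)}|Dv-(Dv)_{B(X,r)}|^2
\end{equation}
for some $\alpha>0$, all $\theta\in(0,1)$ and all solutions $v\in W^{1,2}(B(X,r))$ of $\di a(Dv)=0$. This is automatic when $N=1$, by the De Giorgi--Nash theorem. It also holds for systems if $a$ differs from a positive definite linear map by a field of small Lipschitz constant. In both cases one applies the linear H\"older estimates to difference quotients; see \cite{G}.

\medskip
\noindent{\bf Example.} For $1<p<\infty$ the field $a_0(z)=|z|^{p-2}z$ gives the $p$-Laplacian $\Delta_p$. A compact set $K\subset\R^n$ is \emph{removable for Lipschitz $p$-harmonic functions} if, for every open $\Omega\supset K$, each Lipschitz function on $\Omega$ that is $p$-harmonic in $\Omega\setminus K$ is $p$-harmonic in $\Omega$. The associated capacity is
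$$
\kappa_p(K)=\sup\big\{|\langle\Delta_pu,1\rangle|:\ \|Du\|_{L^\infty(\R^n)}\le1,\ \Delta_pu=0\text{ in }\R^n\setminus K\big\}.
$$
Sets with $\Hd(K)=0$ are easily seen to be removable. The problem that we call after Denjoy asks whether the converse holds for rectifiable sets.
\medskip

For bounded analytic functions this was Denjoy's conjecture, and its solution came from Calder\'on's theorem on the Cauchy integral \cite{C}. That theorem was extended to all Lipschitz graphs by Coifman, McIntosh and Meyer \cite{CMM}, and to uniformly rectifiable sets by David and Semmes \cite{D}, \cite{DS}. Combined with the duality argument of Uy \cite{U} and Davie and {\O}ksendal \cite{DO}, these results settle the case $p=2$; see Mattila and Paramonov \cite{MP}. For $p=2$, a compact set of finite $\Hd$ measure is in fact removable exactly when it is purely unrectifiable \cite{DM}, \cite{NTV}. In particular, Hausdorff measure alone does not decide the question.

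For $p\ne2$ the known characterizations lie on either side of the Lipschitz class. Kilpel\"ainen and Zhong \cite{KZ} proved that $K$ is removable for $C^{0,\gamma}$ solutions, $0<\gamma<1$, if and only if $\mathcal H^{n-p+\gamma(p-1)}(K)=0$. Pokrovskii \cite{P} treated the classes $C^{1,\gamma}$. The gradient estimates of Mingione \cite{Mi} and of Kuusi and Mingione \cite{KM} bound $Du$ in terms of the Riesz potential of order one of $|\nu|$. For a measure carried by a hypersurface and absolutely continuous there, this potential is infinite $|\nu|$-almost everywhere, so cancellation has to be used. To our knowledge the problem was open for $p\neq2$ even for subsets of a hyperplane.

The following theorem solves it for every system that is strongly elliptic near one value of the gradient.

\begin{theorem}\label{T1}
Let $a_0$ be an $\M$-valued field of class $C^1$ near $P_0\in\M$, with $Da_0(P_0)z\cdot z>0$ for $z\ne0$. Let $E\subset\R^n$ be uniformly rectifiable. Then there are $\delta_0,c>0$ with the following property. For every compact $K\subset E$, every $\delta\in(0,\delta_0]$ and every unit vector $e\in\R^N$, there are a Lipschitz map $u:\R^n\to\R^N$ and a Borel function $f:K\to[0,c\delta]$ such that
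$$
\|Du-P_0\|_{L^\infty(\R^n)}\le\delta,\qquad -\di a_0(Du)=ef\,\Hd|_K,\qquad \int_Kf\,d\Hd\ge\frac{c\delta}2\Hd(K).
$$
\end{theorem}

\begin{corollary}\label{C1}
Let $1<p<\infty$ and let $K\subset\R^n$ be compact.
\begin{itemize}
\item[(i)] If $\Hd(K\cap\Gamma)>0$ for some Lipschitz graph $\Gamma$, then $K$ is not removable for Lipschitz $p$-harmonic functions.
\item[(ii)] If $K$ is countably $(n-1)$-rectifiable, it is removable if and only if $\Hd(K)=0$.
\item[(iii)] If $K$ lies in a uniformly rectifiable set $E$, then $\kappa_p(K)\approx\Hd(K)$, with constants depending only on $n$, $p$ and $E$.
\end{itemize}
Parts (i) and (ii) also hold for Lipschitz solutions of the minimal surface equation.
\end{corollary}

\noindent{\it Remark 1.} By (i), a removable set of finite $\Hd$ measure is purely unrectifiable. We do not prove the converse, which would be the nonlinear analogue of \cite{DM} and \cite{NTV}.
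\medskip

Theorem \ref{T1} rests on an estimate for the nontangential maximal function, which we use in the averaged form
\begin{equation}\label{N}
\tilde N_R(Du)(X)=\sup_{0<r\le R}\Big(\fint_{B(X,r)}|Du|^2\Big)^{1/2}.
\end{equation}
At $X\in E$ this dominates the $L^2$ averages over Whitney balls in any cone with vertex $X$, truncated at a height comparable to $R$.

\begin{theorem}\label{T2}
Let $a\in\cA(\lambda,\Lambda)$ satisfy \eqref{H}. Let $E$ be uniformly rectifiable, $\sigma=\Hd|_E$ and $2(n-1)/n<q<\infty$. Suppose that $B$ is a ball of radius $R$ centered on $E$, and that $u\in W^{1,2}(2B;\R^N)$ solves $-\di a(Du)=f\sigma$ in $2B$. Then
$$
\|\tilde N_R(Du)\|_{L^q(B,\sigma)}\le C\|f\|_{L^q(2B,\sigma)}+CR^{(n-1)/q}\Big(\fint_{2B}|Du|^2\Big)^{1/2}.
$$
Here $C$ depends only on $n,N,\lambda,\Lambda,\alpha,C_a,q$ and the uniform rectifiability constants of $E$.
\end{theorem}

\noindent{\it Remark 2.} For $a(z)=z$ this amounts to the boundedness of the maximal Riesz transform, which we do not use. In general $a$ need not be differentiable, close to linear, or the gradient of an energy. Hypothesis \eqref{H} enters only in the last step of the proof, and Proposition \ref{PUR} gives a distributional estimate for every $a\in\cA(\lambda,\Lambda)$.
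\medskip

The method comes from the work of Dindo\v s, Hwang and Mitrea \cite{DHM} on linear systems; see also \cite{DP}. They flatten a graph of small slope and bound the square function by the data plus a small Carleson norm times the nontangential maximal function. They then prove the reverse bound for an averaged maximal function, by integrating by parts above a whole family of dilated stopping time graphs. This refines the single graph argument of \cite{KKPT}, and needs neither a maximum principle nor pointwise regularity.

We carry out this scheme for a nonlinear version of the conormal gradient of Auscher and Axelsson \cite{AA}. Its square function is estimated by a Campanato iteration with Carleson errors, an idea used for Green functions by David, Li and Mayboroda \cite{DLM}. The passage to uniformly rectifiable sets follows David's method of big pieces \cite{D}. Finally, in place of duality we solve a problem in which the source switches itself off wherever the maximal function of the gradient is large.

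Section \ref{S2} collects definitions and known facts. In Section \ref{S3} we deduce Theorem \ref{T1} from Theorem \ref{T2}. Sections \ref{S4} and \ref{S5} treat the square function and the nontangential maximal function on a graph of small slope. Theorem \ref{T2} is proved in Section \ref{S6}, and Corollary \ref{C1} in Section \ref{S7}.

\section{Definitions and background results}\label{S2}

Points are written $X=(x,t)\in\R^{n-1}\times\R$. For $x\in\R^{n-1}$ we put $B(x,r)=B((x,0),r)$, and $\Delta(x,r)$ is the corresponding ball of $\R^{n-1}$. The mean of $g$ over $B$ is $(g)_B$. A matrix $z\in\M$ is written $z=(z',z_n)$, where $z_n$ is its last column.

The class $\cA(\lambda,\Lambda)$ is preserved by rotations and by the substitutions $a\mapsto\tau^{-1}a(\tau\,\cdot)$ and $a\mapsto a(P+\cdot)-a(P)$. We may therefore rotate, multiply a solution and its source by a constant, subtract an affine map from a solution, and assume $a(0)=0$.

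\subsection{Uniformly rectifiable sets}
A closed set $\Gamma$ is \emph{regular} if $\Hd(\Gamma\cap B(X,r))\approx r^{n-1}$ for all $X\in\Gamma$ and $r>0$. It has \emph{big pieces} of a family $\mathcal S$ if for all such $X,r$ some $\Gamma'\in\mathcal S$ satisfies $\Hd(\Gamma\cap\Gamma'\cap B(X,r))\gtrsim r^{n-1}$. A regular set is \emph{uniformly rectifiable} if it has big pieces of the images of balls of $\R^{n-1}$ of radius $r$ under maps with a fixed Lipschitz constant. Lipschitz graphs, taken in any orthonormal coordinates, are examples.

The next statement combines the corona decomposition of \cite{DS} with the theorem of \cite{BHHLN} that corona decompositions give big pieces of big pieces. See also \cite{AS}.

\begin{proposition}\label{BP}
Let $E$ be uniformly rectifiable and $L>0$. Then $E$ has big pieces of a family of regular sets, each of which has big pieces of Lipschitz graphs with constant at most $L$. All constants involved depend only on $L$, $n$ and the constants of $E$.
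\end{proposition}

A regular set $\Gamma$ carries a system of dyadic cubes \cite{Ch}. Each generation partitions $\Gamma$ up to a null set, and a child of $Q$ has size $\ell(Q')$ equal to a fixed fraction, at most $1/2$, of $\ell(Q)$. Moreover
$$
\Gamma\cap B(X_Q,c\ell(Q))\subset Q\subset B(X_Q,\ell(Q))
$$
for some $X_Q\in Q$. We put $B_Q=B(X_Q,2\ell(Q))$, so that $Q'\subset Q$ implies $B_{Q'}\subset B_Q$.

\subsection{The pullback transformation}\label{Spull}
Let $\Gamma$ be the graph of $\phi:\R^{n-1}\to\R$, where $\phi(0)=0$ and $\|\nabla\phi\|_\infty\le L$. Fix an even $\eta\in C_c^\infty(\Delta(0,1))$ with integral one. We use the map of Dahlberg, Kenig, Ne\v cas and Stein on both sides of the graph:
$$
\rho(x,t)=\Big(x,\ t+\int\eta(y)\phi(x-ty)\,dy\Big),\qquad H=D\rho .
$$
Then $|H-I|\lesssim L$. For small $L$ the map $\rho$ is $2$-bi-Lipschitz on $\R^n$ and sends $\{t=0\}$ onto $\Gamma$. Set
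$$
\beta(x,r)^2=\fint_{B(x,r)}|H-(H)_{B(x,r)}|^2 .
$$

\begin{lemma}\label{Lbeta}
For every $R>0$,
$$
\int_0^R\!\!\int_{\Delta(0,R)}\beta(x,r)^2\,\frac{dx\,dr}r\lesssim L^2R^{n-1}.
$$
\end{lemma}

\begin{proof}
The entries of $H-I$ are sums of terms $\int\zeta(y)g(x-ty)\,dy$, where $\zeta\in C_c^\infty(\Delta(0,1))$ and $g$ is a derivative of $\phi$. We may replace $g$ by $g1_{\Delta(0,4R)}$. From the value of such a term at $(x+ry,rt)$ subtract $(\int\zeta)\int\eta(y')g(x-ry')\,dy'$. As a function of $x$, the difference is a Fourier multiplier applied to $g$, with symbol
$$
e^{iry\cdot\xi}\hat\zeta(rt\xi)-\hat\zeta(0)\hat\eta(r\xi).
$$
The mean square of this symbol over $(y,t)\in B(0,1)$ is at most $C\min\{r|\xi|,(r|\xi|)^{-1}\}$. Plancherel's theorem gives the result.
\end{proof}

If $u$ solves \eqref{sys} and $a(0)=0$, then $w=u\circ\rho$ solves
\begin{equation}\label{flat}
-\di F=(\rho^{-1})_*\nu,\qquad F=b(H,Dw),\qquad b(H,z)=(\det H)\,a(zH^{-1})H^{-T}.
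\end{equation}
For matrices $H,\tilde H$ close to $I$, the field $b(H,\cdot)$ satisfies \eqref{mon} with constants comparable to $\lambda,\Lambda$, and
\begin{equation}\label{bH}
|b(H,z)-b(\tilde H,z)|\lesssim|H-\tilde H||z|.
\end{equation}

\subsection{The conormal gradient}
Put $\Phi_H(z)=(z',b(H,z)_n)$. By monotonicity,
$$
|z-\tilde z|^2\lesssim(b(H,z)-b(H,\tilde z))\cdot(z-\tilde z)\lesssim|z-\tilde z|\,|\Phi_H(z)-\Phi_H(\tilde z)|.
$$
For fixed $z'$ the map $z_n\mapsto b(H,z)_n$ is continuous and strongly monotone, hence onto. Thus $\Phi_H$ is a bi-Lipschitz homeomorphism of $\M$ fixing the origin. Its inversion takes the place of the normalization of the transversal coefficient in \cite{DHM}. The \emph{conormal gradient} of $w$ is
$$
U=\Phi_H(Dw)=(D_xw,F_n),\qquad |U|\approx|Dw|.
$$

\subsection{Basic estimates}
Fix an exponent $s$ with $2(n-1)/n<s\le2$, and let $s'$ be its conjugate. Let $\sigma$ be any measure satisfying
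\begin{equation}\label{growth}
\sigma(B(X,r))\le C_0r^{n-1}\qquad(X\in\R^n,\ r>0).
\end{equation}
For a density $f$ we write
$$
\cF(X,r)=\Big(r^{1-n}\int_{B(X,r)}|f|^s\,d\sigma\Big)^{1/s}.
$$
We shall use the following subcritical trace inequality \cite{Ma}.

\begin{proposition}\label{trace}
If $T$ is a closed ball or box with all dimensions comparable to $r$, then
$$
\|\psi-(\psi)_T\|_{L^{s'}(T,\sigma)}\lesssim r^{(n-1)/s'+1-n/2}\|D\psi\|_{L^2(T)} .
$$
The trace map $W^{1,2}(T)\to L^2(T,\sigma)$ is compact. For $\psi\in W^{1,2}_0(B(X,r))$,
\begin{equation}\label{dual}
\Big|\int\psi\cdot f\,d\sigma\Big|\lesssim r^{n/2}\cF(X,r)\|D\psi\|_{L^2}.
\end{equation}
\end{proposition}

Let $O(X,r)^2=\fint_{B(X,r)}|Du-(Du)_{B(X,r)}|^2$. The next lemma is a standard form of the sharp maximal estimates of nonlinear potential theory; compare \cite{Mi}, \cite{KM}.

\begin{lemma}\label{sharp}
If $a\in\cA(\lambda,\Lambda)$ satisfies \eqref{H} and $-\di a(Du)=f\sigma$ in $B(X,R)$, then
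$$
\sup_{r\le R}O(X,r)\lesssim O(X,R)+\sup_{r\le R}\cF(X,r).
$$
\end{lemma}

\begin{proof}
Let $v\in u+W^{1,2}_0(B(X,r))$ solve $\di a(Dv)=0$. By \eqref{mon} and \eqref{dual}, $\fint_{B(X,r)}|Du-Dv|^2\lesssim\cF(X,r)^2$. Hence \eqref{H} gives
$$
O(X,\theta r)\le C\theta^\alpha O(X,r)+C_\theta\cF(X,r).
$$
Choose $\theta$ with $C\theta^\alpha\le1/2$ and iterate.
\end{proof}

\section{The construction of Lipschitz solutions}\label{S3}

In this section we assume Theorem \ref{T2}, whose proof does not depend on what follows here.

\begin{proof}[Proof of Theorem \ref{T1}]
We may assume $\sigma(K)>0$, where $\sigma=\Hd|_E$. Let $A=Da_0(P_0)$, and let $\pi$ be the nearest point projection of $\M$ onto $\{|z|\le\delta_0\}$. Define
$$
a(z)=Az+\big[a_0(P_0+\pi z)-a_0(P_0)-A\pi z\big].
$$
The Lipschitz constant of the bracket tends to zero with $\delta_0$. We fix $\delta_0$ so that $a$ satisfies \eqref{mon} and \eqref{H}. Since $a(z)=a_0(P_0+z)-a_0(P_0)$ for $|z|\le\delta_0$, it suffices to find $f$ as in the statement and $v$ with
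$$
|Dv|\le\delta,\qquad -\di a(Dv)=ef\sigma\quad\text{in }\R^n.
$$
Then $u=P_0X+v$ has the required properties.

Fix $X_0\in K$ and $R$ so large that $K\subset B(X_0,R/8)$, and put $B=B(X_0,R)$. Let $\kappa,\gamma>0$ be parameters, and
$$
\mathcal C=\{f\in L^2(\sigma):\ 0\le f\le\gamma1_K\}.
$$
For $f\in\mathcal C$ let $v_f\in W^{1,2}_0(2B)$ be the unique solution of $-\di a(Dv_f)=ef\sigma$. By \eqref{dual} with $s=2$, we have $\fint_{2B}|Dv_f|^2\lesssim R^{1-n}\|f\|^2_{L^2(\sigma)}$. Theorem \ref{T2} with $q=2$ then gives
\begin{equation}\label{L2}
\int_K\tilde N_R(Dv_f)^2\,d\sigma\le C_1\gamma^2\sigma(K).
\end{equation}
By \eqref{mon} and the compactness of the trace, $f_j\rightharpoonup f$ in $L^2(\sigma)$ implies $Dv_{f_j}\to Dv_f$ in $L^2(2B)$.

For $0<\varepsilon<R/4$ define the continuous function
$$
N^\varepsilon_f(X)=\sup_{\varepsilon\le r\le R}\Big(\fint_{B(X,r)}|Dv_f|^2\Big)^{1/2},\qquad X\in K.
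$$
Choose a continuous $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Consider the map
$$
f\longmapsto\gamma1_K\,\chi(N_f^\varepsilon/\kappa)
$$
of $\mathcal C$ into itself. It takes weakly convergent sequences to uniformly convergent ones. So it is continuous and has relatively compact image, and Schauder's theorem provides a fixed point $f_\varepsilon$. Write $v_\varepsilon=v_{f_\varepsilon}$, and choose $\gamma=\kappa/\sqrt{2C_1}$. By \eqref{L2}, the set where $N^\varepsilon_{f_\varepsilon}>\kappa$ has measure at most $\sigma(K)/2$. Therefore
\begin{equation}\label{mass}
\int f_\varepsilon\,d\sigma\ge\gamma\sigma(K)/2 .
\end{equation}

The measure $f_\varepsilon\sigma$ is carried by the nonempty compact set $S=\{X\in K:N^\varepsilon_{f_\varepsilon}(X)\le2\kappa\}$. Let $Y\in B(X_0,R/8)$ and $r=\max\{\varepsilon,\dist(Y,S)\}$. Then $B(Y,r)\subset B(X,2r)$ for some $X\in S$, and $2r\le R$. Consequently $\fint_{B(Y,r)}|Dv_\varepsilon|^2\lesssim\kappa^2$. If $r>\varepsilon$, then $v_\varepsilon$ solves the homogeneous system in $B(Y,r)$. In that case \eqref{H}, summed over dyadic radii, bounds the mean of $Dv_\varepsilon$ over every smaller concentric ball by $C\kappa$. In either case
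$$
|(Dv_\varepsilon)_{B(Y,\varepsilon)}|\le C_2\kappa,
$$
where $C_2$ is independent of $\varepsilon$, $R$ and $K$. We take $\kappa=\delta/C_2$, so that $\gamma=c\delta$.

Along a sequence $\varepsilon\to0$ we have $f_\varepsilon\rightharpoonup f^R\in\mathcal C$. Hence $Dv_\varepsilon\to Dv^R$ in $L^2$, where $v^R=v_{f^R}$. The means $(Dv_\varepsilon)_{B(\cdot,\varepsilon)}$ have the same limit locally in $L^2$. Thus $|Dv^R|\le\delta$ in $B(X_0,R/8)$, and $f^R$ satisfies \eqref{mass}.

Finally let $R\to\infty$. Subtracting constants and passing to a subsequence, we have $f^R\rightharpoonup f\in\mathcal C$ and $v^R\to v$ locally uniformly, with $|Dv|\le\delta$. Test the equation for $v^R$ with $\zeta^2(v^R-v)$, where $\zeta$ is a cutoff function. This shows that
$$
\int\zeta^2\big(a(Dv^R)-a(Dv)\big)\cdot(Dv^R-Dv)\to0.
$$
So the gradients converge in $L^2_{\rm loc}$, and $-\di a(Dv)=ef\sigma$ in $\R^n$. The bound \eqref{mass} passes to $f$.
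\end{proof}

\section{Estimates for the square function}\label{S4}

In this section and the next we work under the following assumptions.
\begin{itemize}
\item $a\in\cA(\lambda,\Lambda)$ and $a(0)=0$. We do not assume \eqref{H}.
\item $\Gamma$ is a graph as in Section \ref{Spull}, and $\sigma$ satisfies \eqref{growth}. The measure $\sigma$ need not be carried by $\Gamma$.
\item $-\di a(Du)=f\sigma$ in $B(0,100)$, $\fint_{B(0,100)}|Du|^2\le1$, and $f=0$ outside $B(0,100)$.
\item $G\subset\Gamma\cap\overline{B(0,1)}$ is compact and nonempty, and $\cF(X,r)\le1$ for all $X\in G$ and $r>0$.
\end{itemize}
Implicit constants depend only on $n,N,\lambda,\Lambda,s,C_0$, and not on $L$.

We pull back by $\rho$ and keep the names $\sigma$, $f$, $G$ and $\nu=f\sigma$ for the transported objects. Then $G\subset\overline{\Delta(0,1)}$, and $w$ solves $-\di F=\nu$ in $B(0,50)$, with $\int_{B(0,50)}|Dw|^2\lesssim1$. By H\"older's inequality,
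\begin{equation}\label{data}
\int_{B(x,r)}|f|^s\,d\sigma+|\nu|(B(x,r))\lesssim r^{n-1}\qquad\text{whenever }\dist(x,G)\lesssim r.
\end{equation}

We first measure how far $\nu$ is from a constant density on the plane $\{t=0\}$. Let
$$
d(x,r)=\sup\Big\{r^{-n/2}\Big|\int\psi\cdot d\nu\Big|:\ \psi\in C_c^\infty(B(x,r);\R^N),\ \|D\psi\|_{L^2}\le1,\ \int\psi(y,0)\,dy=0\Big\}.
$$

\begin{lemma}\label{Ld}
We have
$$
\iint_{\{\dist(x,G)<r<15\}}d(x,r)^2\,\frac{dx\,dr}r\lesssim1.
$$
\end{lemma}

\begin{proof}
There are finitely many dyadic grids in $\R^{n-1}$ such that every $\Delta(x,r)$ lies in a cube $Q$ of one of them with $r<\ell(Q)\le C_nr$. Fix one of the grids. Call $Q$ \emph{good} if $\dist(Q,G)\le\ell(Q)\le15C_n$. Put $T(Q)=Q\times(-\ell(Q),\ell(Q))$, and define $d(Q)$ as above, with $r=\ell(Q)$ and test functions supported in $T(Q)$. It suffices to show that $\sum_{Q\text{ good}}d(Q)^2|Q|\lesssim1$.

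For good $Q$, let $T'(Q)$ be $T(Q)$ with the boxes $T(Q')$ of its good children removed. The sets $T'(Q)$ are disjoint. Let $g_Q=\nu(T(Q))/|Q|$ if $Q$ is good, and $g_Q=0$ otherwise. Then $|g_Q|\lesssim1$ by \eqref{data}. In the next three displays $Q$ is good and $Q'$ runs over all its children. We have
$$
|Q|g_Q=\sum_{Q'}|Q'|g_{Q'}+\nu(T'(Q)),
$$
and therefore
$$
\sum_{Q'}|Q'||g_{Q'}-g_Q|^2=\sum_{Q'}|Q'||g_{Q'}|^2-|Q||g_Q|^2+2g_Q\cdot\nu(T'(Q)).
$$
When this is summed over the good cubes down to any generation, the first two terms telescope. The last terms add up to at most a constant, by \eqref{data}. Define
$$
\delta(Q)^2=\sum_{Q'}|g_{Q'}-g_Q|^2+\Big(\frac1{|Q|}\int_{T'(Q)}|f|^s\,d\sigma\Big)^{2/s}.
$$
The quantity in parentheses is bounded and $2/s\ge1$. It follows that
\begin{equation}\label{delta}
\sum_{Q\text{ good}}\delta(Q)^2|Q|\lesssim1 .
\end{equation}

Now let $\psi$ be a test function for $d(Q_0)$, where $Q_0$ is good. Write $\psi_Q$ for the mean of $\psi(\cdot,0)$ over $Q$, so that $\psi_{Q_0}=0$. Telescoping along the good boxes that contain a given point, we obtain
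$$
\int\psi\cdot d\nu=\sum_{\substack{Q\subset Q_0\\ Q\text{ good}}}\Big[\sum_{Q'}|Q'|(\psi_{Q'}-\psi_Q)\cdot(g_{Q'}-g_Q)+\int_{T'(Q)}(\psi-\psi_Q)\cdot d\nu\Big].
$$
Here $g_Q$ could be inserted because $\sum_{Q'}|Q'|(\psi_{Q'}-\psi_Q)=0$. Apply Proposition \ref{trace} to $\sigma$ and to Lebesgue measure on $\{t=0\}$. It shows that the bracket is at most $C\delta(Q)\ell(Q)^{n/2}\|D\psi\|_{L^2(T(Q))}$. The boxes of one generation are disjoint, so
$$
d(Q_0)\lesssim\sum_{j\ge0}2^{-j/2}\Big(\sum_{\substack{Q\subset Q_0\text{ good}\\ \ell(Q)=2^{-j}\ell(Q_0)}}\delta(Q)^2\frac{|Q|}{|Q_0|}\Big)^{1/2}.
$$
Square this, multiply by $|Q_0|$ and sum over $Q_0$. The Cauchy--Schwarz inequality and \eqref{delta} complete the proof.
\end{proof}

Fix a scalar $\psi_0\in C_c^\infty(B(0,1))$ with $\int\psi_0(y,0)\,dy=1$. For $B(x,r)\subset B(0,50)$ put $\psi_{x,r}(Y)=r^{1-n}\psi_0((Y-(x,0))/r)$ and
$$
m(x,r)=\int\psi_{x,r}\,d\nu,\qquad M(x,r)=\fint_{B(x,r)}|U|^2 .
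$$
The equation gives $|m|^2\lesssim M$. A constant density $m$ on the plane makes $F_n$ jump by $-m$. We remove this jump and measure what remains:
$$
U_{x,r}=U+1_{\{t>0\}}\,m(x,r)\otimes e_n,\qquad \Theta(x,r)^2=\fint_{B(x,r)}|U_{x,r}-(U_{x,r})_{B(x,r)}|^2 .
$$
Note that $\Theta^2\lesssim M$. Integrals of $\Theta^2$ against $dx\,dr/r$ play the role of the square function.

\begin{lemma}\label{step}
There are $\theta\in(0,1/4)$ and $L_1>0$ such that, if $L\le L_1$ and $B(x,r)\subset B(0,50)$, then
$$
\fint_{\Delta(x,r/4)}\Theta(y,\theta r)^2\,dy\le\frac12\Theta(x,r)^2+C\big(\beta^2M+d^2\big)(x,r).
$$
\end{lemma}

\begin{proof}
By scaling we take $r=1$. Write $B=B(x,1)$, $H_0=(H)_B$, $b_0=b(H_0,\cdot)$ and $Z=(U_{x,1})_B$. The quantities $m,M,\Theta,\beta,d$ are evaluated at $(x,1)$ unless indicated otherwise. Put
$$
\epsilon^2=L^2\Theta^2+\beta^2M+d^2.
$$
We have $|Dw|\lesssim|U_{x,1}-Z|+M^{1/2}$ and $|H-H_0|\lesssim L$. Hence
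\begin{equation}\label{freeze}
\int_B|H-H_0|^2|Dw|^2\lesssim\epsilon^2 .
\end{equation}

Let $\nu_0=m\,\Hd|_{\{t=0\}}$. For $\psi\in C_c^\infty(B)$,
$$
\Big|\int\psi\cdot d(\nu-\nu_0)\Big|=\Big|\int\Big(\psi-\psi_{x,1}\int\psi(y,0)\,dy\Big)\cdot d\nu\Big|\lesssim d\,\|D\psi\|_{L^2}.
$$
Let $v\in w+W^{1,2}_0(B)$ solve $-\di b_0(Dv)=\nu_0$. Testing both equations with $w-v$, and using \eqref{bH} and \eqref{freeze}, we get $\int_B|Dw-Dv|^2\lesssim\epsilon^2$. So the field
$$
V=\Phi_{H_0}(Dv)+1_{\{t>0\}}m\otimes e_n
$$
satisfies
\begin{equation}\label{UV}
\int_B|U_{x,1}-V|^2\lesssim\epsilon^2,\qquad\int_B|V-Z|^2\lesssim\Theta^2+\epsilon^2 .
\end{equation}

Both $b_0$ and $\nu_0$ are invariant under translations in $x$. Caccioppoli's inequality for tangential difference quotients therefore gives
$$
\int_{B(x,1/2)}|DD_xv|^2\lesssim\int_B|D_xv-Z'|^2\lesssim\Theta^2+\epsilon^2 .
$$
This controls the tangential derivatives of $V$ and of $b_0(Dv)$, as well as $\partial_tV'=D_x\partial_tv$. The remaining derivative is given by the equation: in the sense of distributions in $B$,
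$$
\partial_tV_n=-\di_x\big(b_0(Dv)'\big).
$$
Thus $V\in W^{1,2}(B(x,1/2))$, with $\int_{B(x,1/2)}|DV|^2\lesssim\Theta^2+\epsilon^2$.

Let $y\in\Delta(x,1/4)$ and $\theta<1/4$. The function $\psi_{y,\theta}-\psi_{x,1}$ has integral zero over the plane, so $|m(y,\theta)-m|\le C_\theta d$. By Poincar\'e's inequality,
$$
\Theta(y,\theta)^2\lesssim\theta^{-n}\int_{B(y,\theta)}|U_{x,1}-V|^2+\theta^{2-n}\int_{B(y,\theta)}|DV|^2+C_\theta d^2 .
$$
Integration in $y$ gains a factor $\theta^{n-1}$ in the first two terms. With \eqref{UV} we obtain
$$
\fint_{\Delta(x,1/4)}\Theta(y,\theta)^2\,dy\le C(\theta+L^2/\theta)\Theta^2+C_\theta(\beta^2M+d^2).
$$
We choose $\theta$ first, and then $L_1$.
\end{proof}

\begin{corollary}\label{square}
Let $L\le L_1$. Let $h\ge\dist(\cdot,G)$ be a $1$-Lipschitz function on $\R^{n-1}$, and put $\cO=\{(x,r):h(x)<r<15\}$. If $M\lesssim\mu$ on $\cO$, then
$$
\iint_{\cO}\big(\Theta^2+\beta^2M\big)\frac{dx\,dr}r\lesssim1+L^2\mu .
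$$
\end{corollary}

\begin{proof}
For $r<15$ let $J(r)=\int_{\{h<r\}}\Theta(x,r)^2\,dx$, which is finite. If $h(y)<\theta r$ and $|x-y|<r/4$, then $h(x)<r$. Fubini's theorem and Lemma \ref{step} give
$$
J(\theta r)\le\frac12J(r)+C\int_{\{h<r\}}(\beta^2M+d^2)(x,r)\,dx .
$$
Also $J(r)\lesssim1$ for $15\theta\le r<15$. Iterate the inequality, sum, and integrate over this range of $r$ against $dr/r$. This bounds $\iint_\cO\Theta^2\,dx\,dr/r$ by a constant times $1+\iint_\cO(\beta^2M+d^2)\,dx\,dr/r$. Lemmas \ref{Lbeta} and \ref{Ld} finish the proof.
\end{proof}

\section{Bounds for the nontangential maximal function by the square function}\label{S5}

We keep the assumptions of Section \ref{S4}, with $L\le L_1$. Since $U$ need not have pointwise values or derivatives, we work with its averages. Choose $k\in C_c^\infty(\Delta(0,1/2)\times(1/4,1/2))$ with
$$
\int k=1,\qquad\int Yk(Y)\,dY=0.
$$
Such a function necessarily changes sign. Define
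$$
W(x,r)=\int k(Y)\,U((x,0)+rY)\,dY,\qquad \Xi=\Theta+\beta M^{1/2}.
$$
The function $W$ is smooth, and $|W|^2\lesssim M$.

\begin{lemma}\label{LW}
For $\dist(x,G)<r\le15$ we have
\begin{equation}\label{MW}
M\lesssim|W|^2+\Theta^2+1 .
\end{equation}
Moreover $\partial_rW=\sum_{j<n}\partial_j\Psi_j+\omega$, where $\Psi_j$ and $\omega$ are smooth and
$$
|\Psi_j|+r|\nabla_xW|\lesssim\Xi,\qquad\iint_{\{\dist(x,G)<r<15\}}|\omega|\,dx\,dr\lesssim1 .
$$
\end{lemma}

\begin{proof}
Let $Z=(U_{x,r})_{B(x,r)}$. Then $|W+m\otimes e_n-Z|\lesssim\Theta$ and $M\lesssim\Theta^2+|Z|^2+|m|^2$. Since $|m|\lesssim1$ by \eqref{data}, we get \eqref{MW}.

For $j<n$ let $U^j$ be the matrix whose $j$th column is $\partial_tw$, whose last column is $-F_j$, and whose other columns vanish. The equation and the symmetry of second derivatives say that
$$
\partial_tU=\sum_{j<n}\partial_jU^j-\nu\otimes e_n .
$$
Differentiating $W$ in $r$ and writing $Y=(y,t)$, we obtain the stated identity with
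$$
\Psi_j(x,r)=\int k(Y)\,(y_jU+tU^j)((x,0)+rY)\,dY
$$
and
$$
|\omega(x,r)|\lesssim r^{-n}|\nu|\big(\Delta(x,r/2)\times(r/4,r/2)\big).
$$
The integral of $|\omega|$ is at most $C|\nu|(B(0,31))\lesssim1$, by Fubini's theorem.

Let $H_0=(H)_{B(x,r)}$ and $P=\Phi_{H_0}^{-1}(Z-m\otimes e_n)$. On the upper half of $B(x,r)$, the bi-Lipschitz property of $\Phi_{H_0}$ and \eqref{bH} give
$$
|Dw-P|+|F-b(H_0,P)|\lesssim|U_{x,r}-Z|+|H-H_0||Dw| .
$$
So the $L^1$ mean oscillation of $U$ and of each $U^j$ over this half ball is at most $C\Xi$. The kernels defining $\Psi_j$ and $\nabla_xW$ are supported there and annihilate constants. This proves the pointwise bounds.
\end{proof}

The next lemma corresponds to the integration by parts above stopping time graphs in \cite[Section 5]{DHM}. A single graph produces a boundary term that the square function does not control. As in that paper, we average over its dilates.

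\begin{lemma}\label{graphs}
Let $h$, $\cO$ and $\mu\ge1$ be as in Corollary \ref{square}. Then
$$
\int_4^5\!\!\int_{\{0<h<3\}}\big(|W|^2+\Theta^2\big)(x,\tau h(x))\,dx\,d\tau\lesssim\mu^{1/2}+L^2\mu .
$$
\end{lemma}

\begin{proof}
For $\varepsilon>0$ and $\tau\in[4,5]$ let $g=\tau\max\{h,\varepsilon\}$. The region $D=\{g(x)<r<15\}$ is bounded, lies in $\cO$, and stays away from $r=0$. Integrate over $D$ the identity
$$
\partial_r|W|^2=2\sum_j\partial_j(W\cdot\Psi_j)-2\sum_j\partial_jW\cdot\Psi_j+2W\cdot\omega .
$$
This gives
\begin{align*}
\int_{\{g<15\}}|W(x,g)|^2\,dx={}&\int_{\{g<15\}}|W(x,15)|^2\,dx-2\sum_j\int_{\{g<15\}}(W\cdot\Psi_j)(x,g)\,\partial_jg\,dx\\
&+2\iint_D\Big(\sum_j\partial_jW\cdot\Psi_j-W\cdot\omega\Big)\,dx\,dr .
\end{align*}
The first term on the right is at most a constant. In the second we use $|\nabla g|\le5$ and Young's inequality, and absorb half of the left side. In the last we use Lemma \ref{LW} and $|W|\lesssim\mu^{1/2}$. The result is
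$$
\int_{\{g<15\}}\big(|W|^2+\Theta^2\big)(x,g)\,dx\lesssim\mu^{1/2}+\int_{\{g<15\}}\Xi(x,g)^2\,dx+\iint_\cO\Xi^2\,\frac{dx\,dr}r .
$$
Now integrate in $\tau$. Under the substitution $r=\tau\max\{h(x),\varepsilon\}$, the integral of the middle term is at most five times the last term. Apply Corollary \ref{square}, restrict the left side to $\{\varepsilon<h<3\}$, and let $\varepsilon\to0$.
\end{proof}

\begin{proposition}\label{core}
There is a constant $C$ such that, in the original coordinates and for all $\mu\ge C$,
$$
\Hd\big(\{X\in G:\ \tilde N_{50}(Du)(X)^2>C\mu\}\big)\le C\big(L^2+\mu^{-1/2}\big).
$$
\end{proposition}

\begin{proof}
We work in the flat coordinates. Let
$$
\mathcal B=\{(y,r)\in G\times(0,1):M(y,r)>\mu\},\qquad h(x)=\max\Big\{\dist(x,G),\ \sup_{(y,r)\in\mathcal B}(r-|x-y|)\Big\}.
$$
The function $h$ is $1$-Lipschitz, and $h(y)\ge r$ for $(y,r)\in\mathcal B$. Averages of $|Du|^2$ over balls of radius at least $1/2$ are bounded by a constant, and $\rho$ is $2$-bi-Lipschitz. So the set in the statement is contained in the image of $G_\mu=G\cap\{h>0\}$, if $C$ is large.

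We claim that $M\lesssim\mu$ on $\cO=\{h(x)<r<15\}$. Given $(x,r)\in\cO$, choose $y\in G$ with $|x-y|<r$. Then $h(y)<2r$, so $(y,2r)\notin\mathcal B$. Hence $M(y,2r)\le\mu$ if $2r<1$, while $M(y,2r)\lesssim1$ otherwise. Since $M(x,r)\lesssim M(y,2r)$, the claim follows.

Let $x\in G_\mu$, and choose $(y,r)\in\mathcal B$ with $r-|x-y|>h(x)/2$. Then $x\in\Delta(y,r)$ and
$$
r\le h(y)\le h(x)+|x-y|<2r .
$$
Thus $r/2<h<5r/2$ on $\Delta(y,r/2)$. For $\xi$ in this ball and $\tau\in[4,5]$, the ball $B(\xi,\tau h(\xi))$ contains $B(y,r)$ and has radius less than $13r$. Hence $M(\xi,\tau h(\xi))\gtrsim\mu$. If $\mu$ is large, \eqref{MW} gives
$$
(|W|^2+\Theta^2)(\xi,\tau h(\xi))\gtrsim\mu .
$$

From the balls $\Delta(y,r)$ obtained in this way, select a disjoint family whose fivefold dilates cover $G_\mu$. Summing over this family, we find for each $\tau\in[4,5]$ that
$$
\mu\,|G_\mu|\lesssim\int_{\{0<h<3\}}(|W|^2+\Theta^2)(\xi,\tau h(\xi))\,d\xi .
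$$
Average in $\tau$ and apply Lemma \ref{graphs}.
\end{proof}

\section{$L^q$ estimates on uniformly rectifiable sets}\label{S6}

Fix $\lambda,\Lambda,s,C_0$. In this section a \emph{solution} is a map $u$ with $-\di a(Du)=f\sigma$, where $a\in\cA(\lambda,\Lambda)$, $a(0)=0$, and $\sigma$ satisfies \eqref{growth}. Put
$$
\cE(X,r)=\Big(\fint_{B(X,r)}|Du|^2\Big)^{1/2}+\cF(X,r),\qquad\cE^*_R(X)=\sup_{r\le R}\cE(X,r).
$$
We often use that $\cE(Y,r')\lesssim\cE(X,r)$ when $B(Y,r')\subset B(X,r)$ and $r'\approx r$.

\begin{definition}
Let $\Gamma$ be regular. It has property $(P_0)$ if there are $\varepsilon_0,T_0>0$ such that, for all $X_0\in\Gamma$, all $R>0$ and all solutions in $B(X_0,2R)$,
$$
\Hd\big(\{X\in\Gamma\cap B(X_0,R):\cE^*_R(X)\le T_0\,\cE(X_0,2R)\}\big)\ge\varepsilon_0R^{n-1}.
$$
It has property $(P)$ if for every $\varepsilon>0$ there is $T$ such that, in the same situation,
$$
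\Hd\big(\{X\in\Gamma\cap B(X_0,R):\cE^*_R(X)>T\,\cE(X_0,2R)\}\big)\le\varepsilon R^{n-1}.
$$
\end{definition}

These properties concern sources $f\sigma$ that need not lie on $\Gamma$. This is what allows us to pass from one set to another without decomposing the source. The following self-improvement is of John--Str\"omberg type \cite{S}.

\begin{lemma}\label{JS}
Property $(P_0)$ implies property $(P)$. The constant $T$ depends only on $n,s,\varepsilon,\varepsilon_0,T_0$ and the regularity constant of $\Gamma$.
\end{lemma}

\begin{proof}
For a dyadic cube $Q$ of $\Gamma$, write $\cE(Q)=\cE(X_Q,2\ell(Q))$. Apply $(P_0)$ in $B(X_Q,c\ell(Q))$. We obtain a set $S\subset Q$, with $\Hd(S)\ge\varepsilon_1\Hd(Q)$, on which $\cE^*_{c\ell(Q)}\lesssim\cE(Q)$.

If $Q'\subset Q$ contains a point $X\in S$, then $B_{Q'}\subset B(X,3\ell(Q'))\cap B_Q$. We use the first of these two balls when $3\ell(Q')\le c\ell(Q)$, and the second otherwise. In both cases $\cE(Q')\le T_1\cE(Q)$, for a fixed $T_1\ge1$.

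Consider the maximal cubes $Q'\subset Q$ with $\cE(Q')>T_1\cE(Q)$. They miss $S$, so their total measure is at most $(1-\varepsilon_1)\Hd(Q)$. Comparison with their parents shows that $\cE(Q')\le CT_1\cE(Q)$. Repeat the construction inside each of them, $j$ times in all. Outside a set of measure $(1-\varepsilon_1)^j\Hd(Q)$, every subcube of $Q$ containing $X$ has $\cE(Q')\le(CT_1)^j\cE(Q)$. Hence $\cE^*_{\ell(Q)}(X)\lesssim(CT_1)^j\cE(Q)$ at such points.

To conclude, cover $\Gamma\cap B(X_0,R)$ by boundedly many cubes with $R\lesssim\ell(Q)\le R/10$, and take $j$ large. Radii between $\ell(Q)$ and $R$ are controlled directly by $\cE(X_0,2R)$.
\end{proof}

\begin{proposition}\label{PUR}
Every uniformly rectifiable set has property $(P)$.
\end{proposition}

\begin{proof}
First let $\Gamma$ be a graph with Lipschitz constant $L\le L_1$. We verify $(P_0)$ when $L$ is small. After a rigid motion and a dilation, $X_0=0$ and $R=50$. We may assume $\cE(0,100)>0$, and normalize it to equal a small number $\gamma\le1$. Extend $f$ by zero outside $B(0,100)$. The set
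$$
G=\{X\in\Gamma\cap\overline{B(0,1)}:\ \cF(X,r)\le1\text{ for all }r>0\}
$$
is compact. By the Vitali covering lemma, its complement in $\Gamma\cap\overline{B(0,1)}$ has measure at most $C\gamma^s$. Proposition \ref{core} now shows that $\cE^*_{50}\lesssim\mu^{1/2}$ on $\Gamma\cap B(0,1)$, outside a set of measure
$$
C(\gamma^s+L^2+\mu^{-1/2}).
$$
Since $\Hd(\Gamma\cap B(0,1))\ge c_n$, we can fix $\gamma$, $\mu$ and $L_0\le L_1$ so that $(P_0)$ holds whenever $L\le L_0$. By Lemma \ref{JS}, all these graphs have property $(P)$, with uniform constants.

Next let $\Gamma$ be a regular set with big pieces of a family that has property $(P)$ uniformly. Given $X_0\in\Gamma$ and $R$, choose $\Gamma'$ in the family with
$$
\Hd(\Gamma\cap\Gamma'\cap B(X_0,R/4))\ge\varepsilon_2R^{n-1},
$$
and choose a point $X_1$ of this intersection. Apply $(P)$ for $\Gamma'$ in $B(X_1,R/2)$, with $\varepsilon=\varepsilon_2/2$. On a subset of $\Gamma\cap B(X_0,R)$ of measure at least $\varepsilon_2R^{n-1}/2$, we obtain
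$$
\cE^*_{R/2}\lesssim\cE(X_1,R)\lesssim\cE(X_0,2R).
$$
Thus $\Gamma$ has $(P_0)$, and hence $(P)$. We use this observation twice, together with Proposition \ref{BP} for $L=L_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Choose $s$ with $2(n-1)/n<s<\min\{2,q\}$, and let $I=(\fint_{2B}|Du|^2)^{1/2}$. Cover $E\cap B$ by boundedly many dyadic cubes $Q_0$ that meet $B$ and satisfy $R\lesssim\ell(Q_0)\le R/10$. Fix one of them, and for $X\in Q_0$ put
$$
u^\sharp(X)=\sup_{r\le R/2}\big(O(X,r)+\cF(X,r)\big),\qquad u^*(X)=\sup_{X\in Q\subset Q_0}|(Du)_{B_Q}| .
$$
Then $\tilde N_R(Du)\lesssim u^*+u^\sharp+I$ a.e.\ on $Q_0\cap B$. Lemma \ref{sharp} and the Hardy--Littlewood theorem on $E$ give
\begin{equation}\label{sharpq}
\|u^\sharp\|_{L^q(Q_0,\sigma)}\lesssim\|f\|_{L^q(2B,\sigma)}+R^{(n-1)/q}I .
\end{equation}

We claim that for each $\varepsilon>0$ there is $\gamma>0$ such that, for all $\tau>|(Du)_{B_{Q_0}}|$,
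\begin{equation}\label{goodl}
\sigma(\{u^*>2\tau,\ u^\sharp\le\gamma\tau\})\le C\varepsilon\,\sigma(\{u^*>\tau\}).
\end{equation}
The set $\{u^*>\tau\}$ is the union of the maximal cubes $Q\subset Q_0$ with $|(Du)_{B_Q}|>\tau$, and $Q_0$ is not one of them. Consider such a cube that contains a point where $u^\sharp\le\gamma\tau$, and let $P=(Du)_{B_Q}$. Comparison with the parent of $Q$ gives $|P|\le\tau+C\gamma\tau$.

The map $u-PX$ is a solution for the field $a(P+\cdot)-a(P)$, with the same source. For this solution, $\cE(X_Q,2\ell(Q))\lesssim\gamma\tau$. By Proposition \ref{PUR}, there is an exceptional subset of $Q$ of measure at most $C\varepsilon\sigma(Q)$ such that every $Q'\subset Q$ containing a nonexceptional point satisfies
$$
|(Du)_{B_{Q'}}-P|\le C(1+T)\gamma\tau .
$$
For $\gamma$ small it follows that $u^*\le2\tau$ at the nonexceptional points of $Q$. Summing over $Q$ proves \eqref{goodl}.

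Fix $\varepsilon$ so that $C\varepsilon2^q\le1/2$. Multiply \eqref{goodl} by $\tau^{q-1}$ and integrate up to a finite level. Since $\sigma(Q_0)<\infty$, the resulting term on the right is finite and can be absorbed. Letting the level tend to infinity, we get
$$
\|u^*\|_{L^q(Q_0,\sigma)}\lesssim\|u^\sharp\|_{L^q(Q_0,\sigma)}+R^{(n-1)/q}I .
$$
Together with \eqref{sharpq}, this proves the theorem.
\end{proof}

\section{Proof of Corollary \ref{C1}}\label{S7}

Take $N=1$, $a_0(z)=|z|^{p-2}z$ and $|P_0|=1/2$. The field $a_0$ is smooth near $P_0$, and
$$
Da_0(P_0)z\cdot z\ge2^{2-p}\min\{1,p-1\}|z|^2 .
$$
So Theorem \ref{T1} applies, and we use it with $\delta=\min\{\delta_0,1/2\}$. For each compact subset $K$ of a uniformly rectifiable set it yields a function $u$, $p$-harmonic off $K$, with
$$
\|Du\|_{L^\infty(\R^n)}\le1,\qquad|\langle\Delta_pu,1\rangle|\gtrsim\Hd(K).
$$
This is the lower bound in (iii). Applied to $K\cap\Gamma$, it proves (i).

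For the opposite direction we recall the usual covering argument. Let $u$ be Lipschitz in $\Omega$ and $p$-harmonic in $\Omega\setminus K$, where $\Hd(K)<\infty$. Cover $K$ by finitely many open balls of radii $r_i\le\varepsilon$ with $\sum r_i^{n-1}\le C\Hd(K)+\varepsilon$. Let $\zeta$ be the maximum of standard cutoff functions for these balls. Then $\zeta=1$ near $K$, and
$$
\int|D\zeta|\lesssim\sum r_i^{n-1},\qquad\int\zeta\lesssim\varepsilon\sum r_i^{n-1}.
$$
For $\psi\in C_c^\infty(\Omega)$ we have $\langle\Delta_pu,\psi\rangle=\langle\Delta_pu,\zeta\psi\rangle$. Letting $\varepsilon\to0$, we obtain
$$
|\langle\Delta_pu,\psi\rangle|\lesssim\|Du\|_\infty^{p-1}\|\psi\|_\infty\,\Hd(K).
$$
This gives the upper bound in (iii), and shows that null sets are removable. A countably rectifiable set of positive measure meets some Lipschitz graph in positive measure. Hence (ii) follows from (i).

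Finally, the field $a_0(z)=z/\sqrt{1+|z|^2}$ is bounded and satisfies $Da_0(0)=I$. The same arguments, with $P_0=0$, prove (i) and (ii) for the minimal surface equation. \qed

\end{document}
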